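\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\s}{\mathrm{scal}}
\renewcommand{\Re}{\mathrm{Re}}

\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\title{Solutions of spinorial and scalar Yamabe-type equations above the Aubin threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Yamabe-type equations with a potential on closed manifolds of dimension $n\geq 4$, in the range where minimizers need not exist. We show that $(D+V)\psi=|\psi|^{2/(n-1)}\psi$ has a nontrivial solution whenever $D+V$ is invertible and $\min V\neq 0$. The same method gives infinitely many positive solutions of $\Delta u+hu=u^{(n+2)/(n-2)}$ as soon as $\Delta+h$ is coercive and $h$ exceeds the conformal potential at one point. This proves the conjecture of Bahri and Brezis that, for smooth $h$, coercivity alone implies existence.
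\end{abstract}

\section{Introduction}

Let $(M,g,\sigma)$ be a closed connected Riemannian spin manifold of dimension $n$ with Dirac operator $D$. For a smooth real function $V$ we set $P=D+V$. The critical exponents are $p=\frac{2n}{n-1}$ and $q=\frac{2n}{n+1}$.

\begin{defi}
\[ \lambda^+_V=\inf\left\{\frac{\Vert P\psi\Vert_q^2}{(P\psi,\psi)}\ \Big|\ \psi\in C^\infty(M,S),\ (P\psi,\psi)>0\right\}.\]
\end{defi}

For $V=0$ this is the conformal invariant $\lambda^+_{min}$. Its value on the round sphere is $\lambda_*=\frac n2\omega_n^{1/n}$, where $\omega_n=\mathrm{vol}(S^n)$. After rescaling $\psi$, the Euler--Lagrange equation becomes
\begin{equation}\label{EL}
D\psi+V\psi=|\psi|^{p-2}\psi .
\end{equation}

The usual source of solutions is the strict Aubin-type inequality $\lambda^+_V<\lambda_*$. For $V=0$, Ammann \cite{Am} showed that it yields a minimizer. Gro\ss e \cite{Gr} extended this to open manifolds of bounded geometry with suitable $L^q$-bounds, where the threshold is the invariant at infinity. The inequality has been verified under additional hypotheses, see e.g.\ \cite{AHM,IX} and the recent discussion in \cite{WX}. For negative constants $V$, solutions below the threshold were found by Isobe \cite{Is} and by Bartsch and Xu \cite{BX}.

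A positive potential works against the inequality. On the round sphere with $0<V<\frac n2$, differentiating $(D+tV)^{-1}$ gives $P^{-1}<D^{-1}$. Hence $\lambda_V^+=\lambda_*$, and there is no minimizer. We show that \eqref{EL} can nevertheless be solved, with no assumption on the metric, the topology or the size of $V$.

\begin{thm}\label{main1}
Let $n\geq 4$, let $D+V$ be invertible and let $\min_M V\neq 0$. Then \eqref{EL} has a solution $\psi\neq0$. It lies in $C^{1,\alpha}$ and is smooth where it does not vanish.
\end{thm}

\begin{rem}
The hypotheses hold for an open dense set of potentials. The substantial case is $V>0$, since $\min V<0$ gives the strict inequality. The positive sign of the nonlinearity is part of the assertion.
\end{rem}

{\bf Question.} Does Theorem \ref{main1} hold if $\min V=0$? Our proof does not cover this case, and so it does not settle the conformally invariant equation $V=0$. Positivity is needed in Lemma \ref{nosmall}, to control the solutions on $\R^n$ that are not ground states.\\

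The scalar counterpart of \eqref{EL}, with the nonnegative Laplacian $\Delta$ and $h\in C^\infty(M)$, is
\begin{equation}\label{ELs}
\Delta u+hu=u^{\frac{n+2}{n-2}},\qquad u>0 .
\end{equation}
A solution can exist only if $\Delta+h$ is coercive. Bahri and Brezis \cite{BB} conjectured that this is also sufficient. They proved it for $n\leq 5$, and for $n\geq6$ under topological assumptions on $M$. Set $h_g=\frac{n-2}{4(n-1)}\s$. For \eqref{ELs} our method needs the unfavourable sign only at a single point.

\begin{thm}\label{main2}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq4$, not necessarily spin. Let $\Delta+h$ be coercive and let $h>h_g$ at some point. Then \eqref{ELs} has infinitely many solutions.
\end{thm}

\begin{cor}\label{BBc}
On every closed connected Riemannian manifold of dimension $n\geq3$, equation \eqref{ELs} has a solution if and only if $\Delta+h$ is coercive.
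\end{cor}

For symmetric data, such as constant $h>h_g$ on the round sphere, infinitely many solutions were constructed in \cite{CWY,VW} by placing bubbles on a circle.

Like Bahri and Coron \cite{BC} and \cite{BB}, we use sums of $k$ bubbles. In high dimensions the family of all such sums is too expensive. We keep only the configurations that lie in one fibre of a map $M\to\R^{n-1}$. These contain points at distance $O(1/k)$, which makes the energy error tend to zero as $k\to\infty$. If $k$ is a power of two, this small family is still essential, on every manifold. The reason is the Borsuk--Ulam phenomenon behind Gromov's waist theorem \cite{Gro} and the equipartition theorems \cite{BZ,KHA}.\\

Section \ref{pre} sets up the fibres and states the topological tool. Theorem \ref{main1} is proved in Section \ref{spin}. Theorem \ref{main2} and Corollary \ref{BBc} are proved in Section \ref{scal}, which does not depend on Section \ref{spin}. The topological argument is in the Appendix.

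\section{Preliminaries on fibres and configurations}\label{pre}

Throughout, $n\geq4$. We fix a smooth nonincreasing function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

Fix a smooth triangulation of $M$, with $(n-1)$-skeleton $\Sigma$. Map the vertices to $\R^{n-1}$ so that any $n$ of them have affinely independent images, and extend affinely to $\pi:M\to\R^{n-1}$. Then $\pi$ is injective on each $(n-1)$-simplex. In each $n$-simplex its fibres are therefore parallel segments, transverse to all facets. With $\Sigma_z=\Sigma\cap\pi^{-1}(z)$, this gives:
\begin{itemize}
\item[(F1)] A $d$-separated subset of a fibre has at most $C(1+R/d)$ points in any ball of radius $R$.
\item[(F2)] The cardinality of $\Sigma_z$ is bounded, and $\dist(x,\Sigma_{\pi(x)})\leq C\,\dist(x,\Sigma)$.
\end{itemize}

\begin{lem}\label{field}
For every $m$ there is a $C$ with the following property. For small $\varrho>0$ and any set of at most $m$ points, there is a smooth vector field $X$ with $|\nabla^jX|\leq C\varrho^{1-j}$ for $j\leq2$, and with $|\nabla X-\mathrm{id}|\leq C\varrho^2$ on the $\varrho$-neighbourhood of the set.
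\end{lem}

\begin{proof}
Start with $R=\varrho$ and the given points as centres. As long as two centres are closer than $4R$, delete one of them and multiply $R$ by $5$. The $R$-balls around the centres always cover the $\varrho$-neighbourhood. At the end let $r_a$ be the distances from the remaining centres, and set $X=\sum_a\chi(r_a/R)\,r_a\nabla r_a$.
\end{proof}

Let $k=2^l$. Let $\cP$ be the compact space of Borel measures of mass $k$ on $M$, with a metric inducing the weak topology. Let $\cP_j$ be the closed subset of measures supported in at most $j$ points. Then $\cB=\cP_k\setminus\cP_{k-1}$ is a manifold. We set
\[ Z=\{y\in\cB\ |\ \mathrm{supp}\,y\text{ lies in one fibre of }\pi\}.\]

Given an open set $U\neq\emptyset$, the Appendix defines a compact set $F\subset\cB$ of measures $\sum_i\delta_{x_i}$ with all $x_i\in U$. Fix a small $r_0$ such that, for each of them, the closed balls $\overline{B_{2r_0}(x_i)}$ are disjoint and lie in $U$.

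The manifold $\cB$ is locally closed in $\cP$, so some neighbourhood retracts onto it, say by $\mu\mapsto\sum a_i\delta_{x_i}$. We keep the points $x_i$ and replace the $a_i$ by numbers with sum $k$ that are proportional to
\begin{equation}\label{weights}
\int_M\chi\big(\dist(x_i,\cdot)/r_0\big)\,d\mu .
\end{equation}
Near $F$ this is again a retraction, which we call $\Xi$. Let $\cO\subset\cP$ be any open neighbourhood of $F$ whose closure lies in this region and misses $\cP_{k-1}$. Define the compact sets
\[ \cF=\{\mu\in\overline{\cO}\ |\ \Xi(\mu)\in F\},\qquad \partial\cF=\cF\setminus\cO .\]
Since $\Xi$ is a retraction,
\begin{equation}\label{disj}
\cF\cap\cP_k=F,\qquad \partial\cF\cap\cP_k=\emptyset,\qquad \cF\cap\cP_{k-1}=\emptyset .
\end{equation}

\begin{lem}\label{link}
Let $Y_0\subset Y\subset\cP_k$ be compact sets with $Y\setminus Y_0=Z\cap\cW'$, where $\cW'\subset\cB$ is open and contains $F$. Let $\mu:Y\times[0,1]\to\cP$ be continuous with $\mu(y,0)=y$. Let $A_0$ be a relatively open and closed subset of $\mu^{-1}(\cF)$ which contains $\mu^{-1}(\cF)\cap(Y\times\{0\})$. Then $A_0$ meets one of the sets
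\[ Y_0\times[0,1],\qquad Y\times\{1\},\qquad \mu^{-1}(\partial\cF).\]
\end{lem}

The proof is given in Appendix \ref{app}.

\section{The spinorial problem}\label{spin}

We use the dual formulation, cf.\ \cite{Am,Is}. Let $G=P^{-1}$ and fix $q'\in(1,q)$. On
\[ \cS=\Big\{\phi\in L^q(M,S)\ \Big|\ \int_M|\phi|^q=k\Big\}\]
we consider the bounded functionals
\[ J(\phi)=\lambda_*(G\phi,\phi),\qquad N(\phi)=\int_M|\phi|^{q'} .\]
We extend both to $L^q\setminus\{0\}$ as $C^1$-functions that are homogeneous of degree zero. A sum of $k$ highly concentrated bubbles of unit mass has $J$ close to $k$ and $N$ close to $0$.\\

{\bf Strategy.} If \eqref{EL} has no solution, all spinors with $J\geq k/2$ can be deformed into concentrated ones without decreasing $J$ (Lemma \ref{deform}). On the other hand, bubbles along a fibre can be oriented so that they attract each other (Lemma \ref{twist}). The family over $Z$ can therefore be raised above the level $k$ without dropping much below it (Lemma \ref{test}). The two facts together contradict Lemma \ref{link}.\\

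On $\R^n$ the kernel of $D^{-1}$ is $G_0(v-w)$ with $G_0(v)=-\omega_{n-1}^{-1}|v|^{-n}v\cdot$. The kernel of $D^{-2}$ is the Newton kernel $\Gamma(v-w)$. We use the standard expansion of the kernel of $G$. In normal coordinates at $x$, with spinors trivialized by radial parallel transport,
\begin{equation}\label{green}
G(v,w)=G_0(v-w)-V(x)\Gamma(v-w)+O\big((|v|+|w|)^2|v-w|^{1-n}\big).
\end{equation}
Globally, $|G|\leq C\,\dist^{1-n}$ and $|\nabla G|\leq C\,\dist^{-n}$.

Since $\lambda^+_{min}(S^n)=\lambda_*$, conformal invariance gives
\begin{equation}\label{sharp}
\lambda_*(G_0\phi,\phi)\leq\Vert\phi\Vert_q^2\quad\text{on }\R^n .
\end{equation}
Killing spinors give the extremals
\[ \Phi(v)=c\,(1+|v|^2)^{-\frac n2-1}(1-v)\cdot\xi,\qquad |\xi|=1,\quad\Vert\Phi\Vert_q=1,\]
which satisfy $\lambda_*G_0\Phi=|\Phi|^{q-2}\Phi$, see \cite{Am,AHM}.

Let $\xi\in S_x$ be a unit spinor and $0<\epsilon\leq R$, with $R$ small. The \emph{bubble} with data $(x,\xi,\epsilon,R)$ is $\Phi(v/\epsilon)$ on $B_R(x)$ and zero elsewhere, normalized in $L^q(M)$.

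\begin{lem}\label{bubble}
There are constants $c_n,c_n'>0$ such that every bubble satisfies
\[ \lambda_*(G\phi,\phi)=1-c_nV(x)\epsilon+O\big(\epsilon^2/R+(\epsilon/R)^n\big).\]
Two bubbles with data $(x_i,\xi_i,\epsilon_i,R)$ and $d_{12}=\dist(x_1,x_2)\geq4R$ satisfy
\[ \lambda_*(G\phi_2,\phi_1)=c_n'(\epsilon_1\epsilon_2)^{\frac{n-1}2}\Big[\langle G(x_1,x_2)\xi_2,\xi_1\rangle+d_{12}^{1-n}\,O\Big(\frac R{d_{12}}+\frac{\epsilon_1+\epsilon_2}R\Big)\Big].\]
\end{lem}

\begin{proof}
We have $|\Phi|\leq C(1+|v|)^{-n-1}$. The part of $\Phi$ outside radius $R/\epsilon$ thus has $\int|\Phi|^q=O((\epsilon/R)^n)$ and $\int|\Phi|=O(\epsilon/R)$.

By the equation of $\Phi$, removing this part changes $(G_0\Phi,\Phi)$ by $O((\epsilon/R)^n)$. The second term of \eqref{green} contributes $-V(x)\epsilon\,(c_n+O(\epsilon/R))$, where $c_n=\lambda_*(\Gamma\Phi,\Phi)>0$. The remainder in \eqref{green} and the volume element contribute $O(\epsilon^2)$, because
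\[ \iint|v|^2|\Phi(v)|\,|v-w|^{1-n}|\Phi(w)|<\infty .\]

For the second formula, freeze $G$ at $(x_1,x_2)$ and note that $\int\Phi$ is a positive multiple of $\xi$.
\end{proof}

\begin{lem}\label{conc}
Let $\phi_j\in\cS$ with $N(\phi_j)\to0$ and $|\phi_j|^q\to\mu$ in $\cP$. Then
\[ \limsup_{j\to\infty} J(\phi_j)\leq k\,\max_{x\in M}\mu(\{x\})^{1/n}.\]
\end{lem}

\begin{proof}
Partition $M$ into finitely many sets $A_i$ of diameter at most $\varrho$ with $\mu(\partial A_i)=0$. The contribution of a pair of different sets to $J$ tends to zero. Indeed, a thin neighbourhood of the boundaries carries little mass, while outside it the kernel is bounded and $\Vert\phi_j\Vert_1\to0$.

For the diagonal terms we use \eqref{green}, \eqref{sharp} and the Hardy--Littlewood--Sobolev inequality. This gives $\limsup J\leq(1+C\varrho)\sum_i\mu(A_i)^{1+1/n}$. Now let $\varrho\to0$.
\end{proof}

The limits of almost critical sequences will satisfy
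\begin{equation}\label{pen}
G\phi=B|\phi|^{q-2}\phi+\nu|\phi|^{q'-2}\phi,\qquad B\geq\frac1{4\lambda_*},\quad\nu\geq0,\quad 0<\int_M|\phi|^q\leq k .
\end{equation}
For such a $\phi$, the spinor $\psi=G\phi$ solves $P\psi=f\psi$ with $f=f(|\psi|)$ and $0\leq f\leq C|\psi|^{p-2}$. In particular $f\in L^n$. Splitting $f$ into a bounded part and a part that is small in $L^n$, the usual bootstrap gives $\psi\in W^{1,t}$ for all $t<\infty$. The map $\psi\mapsto f\psi$ is locally Lipschitz, so $\psi\in W^{2,t}$. If $\nu=0$, a multiple of $\psi$ solves \eqref{EL} and has the regularity stated in Theorem \ref{main1}.

\begin{lem}\label{PS}
Let $\phi_j\in\cS$ and $\alpha_j\geq0$ satisfy $2J(\phi_j)-\alpha_jq'\geq k/2$, $\inf_jN(\phi_j)>0$ and $(dJ-\alpha_j\,d\log N)(\phi_j)\to0$. Then a subsequence converges in $L^{q'}$ to a solution of \eqref{pen}. If all $\alpha_j$ vanish, then $\nu=0$.
\end{lem}

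\begin{proof}
The assumption says that the equation in \eqref{pen} holds up to $o(1)$ in $L^p$, with
\[ B_j=\frac{2J(\phi_j)-\alpha_jq'}{2\lambda_*k},\qquad \nu_j=\frac{\alpha_jq'}{2\lambda_*N(\phi_j)} .\]
Along a subsequence these numbers converge, $\phi_j\rightharpoonup\phi$, and $G\phi_j\to G\phi$ almost everywhere. The right-hand side of \eqref{pen} is a homeomorphism of each fibre. So, along a further subsequence, $\phi_j\to\phi$ almost everywhere, and hence in $L^{q'}$.
\end{proof}

The next lemma is the only place where positivity of $V$ enters. We use a Pohozaev identity at an intermediate scale, an idea taken from Devillanova and Solimini \cite{DS}.

\begin{lem}\label{nosmall}
Let $V>0$. There is a $\delta_0=\delta_0(k)>0$ such that $N(\phi)\geq\delta_0$ for every solution of \eqref{pen}.
\end{lem}

\begin{proof}
Let $\psi=G\phi$ and $\epsilon=\Vert\psi\Vert_2^2$. Since $G:L^q\to L^2$ is compact, it suffices to bound $\epsilon$ from below. We have $\Vert\psi\Vert_p+\Vert\nabla\psi\Vert_q+\Vert f\Vert_n\leq C$. Let
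\[ s=\frac{2n}{n+3/2},\qquad \frac1{s_*}=\frac1s+\frac1n .\]
As $n\geq4$, we have $s_*>1$.

\emph{Step 1: an $L^s$-bound.} On the set where $|\psi|^{p-2}\leq\gamma/\epsilon$ we have $\int f^n\leq C\gamma$. The complement has volume at most $\gamma^{1-n}\epsilon^n$. H\"older's inequality gives
\[ \Vert\psi\Vert_s\leq C\Vert f\psi\Vert_{s_*}\leq C\gamma^{1/n}\Vert\psi\Vert_s+C_\gamma\,\epsilon^{\,n/s_*-n/q}.\]
For small $\gamma$ we obtain $\Vert\psi\Vert_s^2\leq C\epsilon^{5/2}$.

\emph{Step 2: the region without concentration.} Put $\varrho=\epsilon^{5/9}$. Call $x$ good if $\Vert f\Vert_{L^n(B_\varrho(x))}$ is below a small fixed constant. For a cut-off function $\eta$ in such a ball, the term $f\eta\psi$ can be absorbed in the elliptic estimate for $\eta\psi$. Thus
\[ \Vert\eta\psi\Vert_{\frac{nt}{n-t}}+\Vert\nabla(\eta\psi)\Vert_t\leq C\Vert\,|d\eta|\,\psi\Vert_t\qquad\text{for }t=s\text{ and }t=q.\]
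Since $\frac{ns}{n-s}\geq q$, the two cases combine to
\[ \int_{B_{\varrho/4}(x)}\big(|\psi||\nabla\psi|+|\psi|^p\big)\leq C\varrho^{-5/2}\Vert\psi\Vert^2_{L^s(B_\varrho(x))}.\]
We sum over a cover of the good set with bounded overlap, using $s\leq2$. By Step 1, the integral over the good set is at most $C(\epsilon/\varrho)^{5/2}=C\epsilon^{10/9}$.

The remaining points lie in a bounded number of balls of radius $2\varrho$. Lemma \ref{field} provides a vector field with $|X|\leq C\varrho$ and $|\nabla X|\leq C$ on $M$, and with $|\nabla X-\mathrm{id}|\leq C\varrho^2=C\epsilon^{10/9}$ on these balls. Altogether,
\begin{equation}\label{err}
\int_M|\nabla X-\mathrm{id}|\big(|\psi||\nabla\psi|+|\psi|^p\big)\leq C\epsilon^{10/9}.
\end{equation}

\emph{Step 3: the Pohozaev identity.} Let $\mathcal L_X$ be the metric Lie derivative of spinors. By \cite{BG}, $[D,\mathcal L_X]=\frac12\sum_{i,j}(\mathcal L_Xg)_{ij}\,e_i\cdot\nabla_j$ up to Clifford multiplication by a vector field. Let $H(t)=\int_0^tf(r)r\,dr$. Pairing with $\psi$ and integrating by parts gives
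\[ \int_M\frac12\sum_{i,j}(\mathcal L_Xg)_{ij}\,\Re\langle e_i\cdot\nabla_j\psi,\psi\rangle=\int_M\mathrm{div}X\,\big(f|\psi|^2-2H\big)+X(V)|\psi|^2 .\]
Replacing $\frac12\mathcal L_Xg$ by $g$ and $\mathrm{div}X$ by $n$ produces an error controlled by \eqref{err}. Hence
\[ \int_M\big(V+X(V)\big)|\psi|^2+(n-1)\int_M\big(f|\psi|^2-pH\big)\leq C\epsilon^{10/9}.\]
By \eqref{pen}, $|\psi|/|\phi|^{q-1}=B+\nu|\phi|^{q'-q}$ is nonincreasing in $|\phi|$. So $f(t)/t^{p-2}$ is nondecreasing, and $f|\psi|^2\geq pH$. We obtain $(\min V-C\varrho)\,\epsilon\leq C\epsilon^{10/9}$, which is impossible for small $\epsilon>0$.
\end{proof}

\begin{lem}\label{deform}
Let $V>0$ and $k\geq4$, and assume that \eqref{EL} has no nontrivial solution. For every $\delta\in(0,\delta_0)$ there are a $\delta'>0$ and a continuous map $\Theta:\{J\geq k/2\}\to\cS$ such that
\[ J\circ\Theta\geq J,\qquad N\circ\Theta\leq\delta,\qquad \Theta=\mathrm{id}\ \text{ where }N\leq\delta'/2 .\]
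\end{lem}

\begin{proof}
Let $\delta'=\delta\exp(-\sup J)$ and $\mathcal K=\{\phi\in\cS\ |\ J\geq k/2,\ N\geq\delta'\}$. By Lemmas \ref{PS} and \ref{nosmall} there is a $c>0$ such that $\Vert dJ\Vert\geq2c$ on $\mathcal K$, and
\[ \Vert dJ-\alpha\,d\log N\Vert\geq2c\quad\text{on }\mathcal K\cap\{N\leq\delta\},\text{ for all }\alpha\in[0,1].\]
At each point of the latter set we separate this segment from the origin. This gives a unit vector on which both $dJ$ and $dJ-d\log N$ exceed $c$.

A partition of unity now yields a bounded, locally Lipschitz map $W:\cS\to L^q$ with these properties:
\begin{itemize}
\item $dJ(W)\geq0$ everywhere, and $dJ(W)\geq c$ on $\mathcal K$;
\item $dJ(W)\geq d\log N(W)$ on $\mathcal K\cap\{N\leq\delta\}$;
\item $W=0$ where $N\leq\delta'/2$.
\end{itemize}
Extend $W$ homogeneously of degree one and project its flow to $\cS$. Every trajectory in $\{J\geq k/2\}$ reaches $\{N\leq\delta'\}$ before the time $\sup J/c$. It cannot return to $N=\delta$, since this would raise $J$ by at least $\log(\delta/\delta')=\sup J$. Let $\Theta$ be the flow at the time $\sup J/c$.
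\end{proof}

The interaction of two bubbles has no fixed sign. We make it positive along the fibres by adding a spiral, in the manner of Nash \cite{Na}. The constants in the next two lemmas do not depend on $k$.

\begin{lem}\label{twist}
There are $c_0,\tau_0>0$ and unit spinor fields $\xi=\xi_{z,\tau}$, depending continuously on $z\in\pi(M)$ and $\tau\geq\tau_0$, such that
\[ \Re\langle G(x,x')\xi(x'),\xi(x)\rangle\geq c_0\,\tau\,\dist(x,x')^{2-n}\]
for all $x,x'\in\pi^{-1}(z)$ with $0<\dist(x,x')\leq c_0/\tau$.
\end{lem}

\begin{proof}
Apply Lemma \ref{field} to $\Sigma_z$ with $\varrho=1/\tau$, and multiply by $\tau$. This gives a field $X$ with $|\nabla^jX|<C\tau^j$ for $j\leq2$, and with $g(\nabla_vX,v)>\tau/2$ for unit vectors $v$ at $\Sigma_z$. These conditions are convex in $X$ and open in $(z,\tau)$. By a partition of unity we may let $X$ depend continuously on $(z,\tau)$. By (F2) there is a $c_1>0$ such that
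\begin{equation}\label{strain}
g(\nabla_vX,v)\geq\tau/4\quad\text{at all }x\in\pi^{-1}(z)\text{ with }\dist(x,\Sigma)\leq3c_1/\tau .
\end{equation}
Choose $\beta:M\to[0,1]$, continuously in $\tau$, with $|\nabla^j\beta|\leq C\tau^j$ for $j\le 2$. We require $\beta=0$ where $\dist(\cdot,\Sigma)\leq c_1/\tau$ and $\beta=1$ where $\dist(\cdot,\Sigma)\geq3c_1/\tau$.

The real rank of $S$ exceeds $n$, so there is a smooth unit spinor field $\xi_0$. On each $n$-simplex we fix the following smooth data: a unit field $T$ tangent to the fibres, a function $\ell$ with $T(\ell)\geq1$, and a unit spinor field $\eta$ that is orthogonal over $\R$ to $\xi_0$ and $T\cdot\xi_0$. Then $T\cdot\eta$ is orthogonal to both as well. For a small constant $\gamma>0$ put
\[ \zeta=\xi_0-\gamma X\cdot\xi_0+\beta^2\big(\cos(\tau\ell)\,\eta-\sin(\tau\ell)\,T\cdot\eta\big).\]
This field is smooth on $M$, with $\frac12\leq|\zeta|\leq2$ and $|\nabla^j\zeta|\leq C\tau^j$ for $j\le 2$.

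Let $Q(v)=\Re\langle v\cdot\nabla_v\zeta,\zeta\rangle$ for unit vectors $v$. Where $\beta=0$ we have
\[ Q(v)=\gamma\, g(\nabla_vX,v)+O(\gamma^2\tau+1).\]
In the interior of a simplex, the orthogonality relations give
\[ Q(T)\geq\tau\beta^4+\gamma\, g(\nabla_TX,T)-C\gamma\tau(\beta+\gamma)-C .\]
On the fibre, the second term dominates where $\beta\leq1/(16C)$, by \eqref{strain}. Elsewhere the first term dominates, once $\gamma$ is small. So for fixed small $\gamma$ and large $\tau$ we have $Q\geq c\tau$ on the fibre. This holds for all $v$ where $\dist(\cdot,\Sigma)<c_1/\tau$, and for $v=\pm T$ elsewhere.

Now let $x,x'$ lie in the fibre, with $x'=\exp_x(rv)$ and $r<c_1/\tau$. If $\dist(x,\Sigma)\geq c_1/\tau$, both points lie on one segment, and $v=\pm T+O(r)$. In all cases $Q(v)\geq c\tau/2$ at $x$. By \eqref{green} and Taylor's formula,
\[ \omega_{n-1}\Re\langle G(x,x')\zeta(x'),\zeta(x)\rangle=r^{2-n}\big(Q(v)+O(r\tau^2+1)\big).\]
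Thus $\xi=\zeta/|\zeta|$ has the required property.
\end{proof}

For $y=\sum a_i\delta_{x_i}\in Z$ we write $d_{ij}=\dist(x_i,x_j)$, $d_i=\min_{j\neq i}d_{ij}$ and $d=\min_id_i$. For $\kappa>0$ let
\[ Y=\{y\in Z\ |\ d\geq\kappa,\ \max_i|a_i-1|\leq\tfrac12\}.\]
Let $Y_0\subset Y$ be the set where equality holds in one of the two conditions.

\begin{lem}\label{test}
There is a $\theta\in(0,\frac14)$ such that, for all large $k$ and all $\kappa>0$, there is a continuous map $\phi:Y\times[0,1]\to\cS$ with the following properties.\\
\textbf{i)} $J\geq k-\frac1{2n}$ everywhere.\\
\textbf{ii)} $J\geq k+\theta$ on $Y_0\times[0,1]$ and on $Y\times\{1\}$.\\
\textbf{iii)} For fixed $k$ and $\kappa\to0$, both $N(\phi(y,0))$ and the distance of $|\phi(y,0)|^q$ from $y$ tend to zero, uniformly in $y$.
\end{lem}

\begin{proof}
We will fix $L\geq2$, $\vartheta\leq\frac14$ and $t_0\leq\vartheta/2$, in this order. By (F1) we have $d\leq C/k$. So $\tau=c_0/(Ld)$ exceeds $\tau_0$ for large $k$. Let $z$ be the common value of the $\pi(x_i)$. Let $s_i\geq0$ be proportional to $\chi(d_i/d)$, with $\sum s_i^2=1$. For $0<t\leq t_0$ let $\phi_i$ be the bubble at $x_i$ with
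\[ \xi_i=\xi_{z,\tau}(x_i),\qquad\epsilon_i=td\,\big(s_i+\tfrac1k\big)^{\frac2{n-1}},\qquad R=\vartheta d .\]
The supports are disjoint, so $\phi=\sum a_i^{1/q}\phi_i$ lies in $\cS$.

\emph{Interactions.} Put $b_i=a_i^{1/q}(s_i+\frac1k)$, so that $\sum b_i^2\leq C$. By (F1),
\begin{equation}\label{tail}
\sum_{j:\ d_{ij}\geq L'd}(d/d_{ij})^{n-1}\leq C(L')^{2-n}\qquad\text{for all }i\text{ and all }L'\geq1 .
\end{equation}
By Lemma \ref{twist}, all pairs with $d_{ij}\leq Ld$ interact positively. If $s_i>0$, a nearest neighbour $x_j$ of $x_i$ has $d_{ij}\leq2d$ and $s_j\geq s_i$. Hence
\[ d^{n-1}\sum_{i\neq j}b_ib_j\,\Re\langle G(x_i,x_j)\xi_j,\xi_i\rangle\geq cL^{-1}-CL^{2-n}.\]
As $n\geq4$, we can fix $L$ so that the right-hand side is positive.

\emph{Errors.} By \eqref{tail} with $L'=1$, the errors in the second formula of Lemma \ref{bubble} add up to $O((\vartheta+t/\vartheta)t^{n-1})$. The terms $(\epsilon_i/R)^n$ add up to $O((t/\vartheta)^n)$. We fix $\vartheta$ and then $t_0$ so small that both are absorbed by the interaction. By H\"older's inequality,
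\[ \sum_i\epsilon_i\leq Cd\,k^{1-\frac1{n-1}}\leq Ck^{-\frac1{n-1}} .\]
Finally, $\sum a_i^{2/q}\geq k+c\sum(a_i-1)^2$ by convexity. We arrive at
\[ J(\phi)\geq k+c\sum_i(a_i-1)^2+c\,t^{n-1}-Ck^{-\frac1{n-1}} .\]

Let $t$ run linearly from $t_0\kappa/d$ to $t_0$. Then i) and ii) hold for large $k$, since $t=t_0$ throughout if $d=\kappa$. At the start we have $\epsilon_i\leq2\kappa$ for all $i$, which gives iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
First let $V(x)<0$ at some point, and take $k=1$. Lemma \ref{bubble} with fixed $R$ gives $\sup J>1$. Ekeland's principle provides a maximizing sequence with $dJ\to0$. By Lemma \ref{conc}, $N$ stays away from zero along it. So Lemma \ref{PS} yields a solution.

Now let $V>0$, and assume that there is no solution. Fix a large $k=2^l$ as in Lemma \ref{test}, and take $U=M$. Choose $a$ with $\frac k{k+1}<a<1-\frac1{2k}$, and put $b=1+\theta/k$.

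\emph{Discarding diffuse mass.} Let $r>0$ be small. Call $\mu\in\cP$ \emph{admissible} if some ball of radius $r$ has mass greater than $a$. Call it \emph{heavy} if some such ball has mass greater than $b$. Put
\[ m_\mu(x)=\int_M\chi\big(\dist(x,\cdot)/2r\big)\,d\mu .\]
For admissible $\mu$, let $\mathcal R\mu\in\cP$ be the normalization of the nonzero measure $(m_\mu-a)_+\,\mu$. The map $\mathcal R$ is continuous.

As $(k+1)a>k$, the set $\{m_\mu>a\}$ contains no $k+1$ points that are pairwise $8r$ apart. So $\mathcal R\mu$ is carried by $k$ balls of radius $8r$. We claim that, if first $\cO$ and then $r$ are small enough,
\begin{equation}\label{avoid}
\mathcal R\mu\notin\partial\cF\ \text{ for admissible }\mu,\qquad \mathcal R\mu\notin\cF\ \text{ for heavy }\mu .
\end{equation}
The first statement follows from \eqref{disj}. For the second, suppose that $\mathcal R\mu\in\overline\cO$. Then the $k$ balls are far apart, and the ratios of their $\mathcal R\mu$-masses are less than $b$. If $\mu$ is heavy, one ball has mass at least $b(b-a)$ before normalization. For some other ball, the concentric ball of radius $12r$ has $\mu$-mass less than $1$. This ball has mass at most $1-a$ before normalization. The ratio exceeds $b$, a contradiction.

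\emph{The homotopy.} We have $(1-\frac1{2nk})^n>a$ and $(1+\theta/k)^n>b$. By Lemma \ref{conc} there is thus a $\delta\in(0,\delta_0)$ with the following property. If $N(\phi)\leq\delta$, then $|\phi|^q$ is admissible when $J(\phi)\geq k-\frac1{2n}$, and heavy when $J(\phi)\geq k+\theta$. Take $\Theta$ from Lemma \ref{deform}, and then take $\phi$ from Lemma \ref{test} with $\kappa$ so small that $\Theta$ fixes all $\phi(y,0)$. We concatenate the three homotopies
\[ (1-t)y+t\,\mathcal Ry,\qquad \mathcal R\big((1-t)y+t|\phi(y,0)|^q\big),\qquad \mathcal R\big(|\Theta\phi(y,t)|^q\big).\]

The first one stays in $\cP_k$, and so avoids $\partial\cF$. It avoids $F$ if $y\in Y_0$. Indeed, it could meet $F$ only if the points of $y$ were far apart. In that case the largest weight exceeds $1$, and $\mathcal R$ does not decrease it.

For the second homotopy, note that every $y$ has an atom of mass at least $1$. If $y\in Y_0$, some ball of radius $r/2$ has mass at least $1+\frac1{4k}>b$. To see this, observe that either some weight is at most $\frac34$, or some weight equals $\frac32$, or two weights above $\frac34$ lie at distance $\kappa$. By Lemma \ref{test}.iii, for small $\kappa$ the argument of $\mathcal R$ is therefore admissible, and it is heavy over $Y_0$.

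In the third homotopy, the argument of $\mathcal R$ is admissible by the choice of $\delta$. It is heavy over $Y_0$ and at $t=1$.

By \eqref{avoid}, the concatenation $\mu$ avoids $\partial\cF$, and it avoids $\cF$ over $Y_0$ and at the final time. For small $\kappa$ the pair $(Y,Y_0)$ is of the form required in Lemma \ref{link}. That lemma, with $A_0=\mu^{-1}(\cF)$, gives a contradiction.
\end{proof}

\section{The conjecture of Bahri and Brezis}\label{scal}

In this section $p=\frac{2n}{n-2}$, and $\Lambda$ is the best constant in $\Lambda\Vert u\Vert_p^2\leq\Vert du\Vert_2^2$ on $\R^n$. We assume the hypotheses of Theorem \ref{main2} and set
\[ E(u)=\int_M|du|^2+hu^2,\qquad \cE(u)=\Big(\frac{E(u)}{\Lambda\Vert u_+\Vert_p^2}\Big)^{n/2}.\]
On $\cS=\{u\in H^1\ |\ \int u_+^p=k\}$ we have $\cE=k\,(E/k\Lambda)^{n/2}$. We need three known results.

\begin{thm}\label{known}\hfill\\
\textbf{i)} \cite{Li} If $u_j\rightharpoonup0$ in $H^1(M)$ and $|u_j|^p\to\mu$, then $\mu$ is purely atomic and $\liminf\Vert du_j\Vert_2^2\geq\Lambda\sum_x\mu(\{x\})^{2/p}$. On $\R^n$, every normalized minimizing sequence for $\Lambda$ subconverges to an extremal, after translations and dilations.\\
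\textbf{ii)} \cite{St}, \cite[Chap.~3]{DHR} If $\cE|_\cS$ has a Palais--Smale sequence at a level $c\notin\Z$, then \eqref{ELs} has a solution $u$ with $c-\cE(u)\in\Z$.\\
\textbf{iii)} \cite{Dr} If $\s(x_0)<0$, all domains in a sufficiently small ball around $x_0$ satisfy the Euclidean isoperimetric inequality.
\end{thm}

Under a conformal change $g\mapsto f^2g$, equation \eqref{ELs} keeps its form and $h-h_g$ is multiplied by $f^{-2}$. Let $h(x_0)>h_g(x_0)$. We choose $f$ with $f(x_0)=1$ so that the new scalar curvature at $x_0$ is negative and close to zero. We may thus assume $\s(x_0)<0<h(x_0)$. By Theorem \ref{known}.iii and Schwarz symmetrization, there is a ball $U$ around $x_0$ with
\begin{equation}\label{loc}
E(u)\geq\Lambda\Vert u\Vert_p^2+c\Vert u\Vert_2^2\qquad\text{for all }u\in H^1_0(U).
\end{equation}
We use this $U$ to define $F$. The first step is an energy barrier over $\cF$.

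\begin{lem}\label{barrier}
Fix $k$. If $\cO$ is small, there are $c,\delta>0$ such that every $u\geq0$ in $\cS$ with $u^p\in\cF$ and $\Vert u\Vert_2\leq\delta$ satisfies
\[ E(u)\geq k\Lambda+c\Vert u\Vert_2^2 .\]
If moreover $u^p\in\partial\cF$, then $E(u)\geq k\Lambda+c$.
\end{lem}

\begin{proof}
For $\mu\in\cF$ let $\Xi(\mu)=\sum\delta_{x_i}$. Put $B_i'=B_{r_0}(x_i)$, $B_i=B_{2r_0}(x_i)$ and $A=M\setminus\bigcup B_i'$. The $k$ integrals \eqref{weights} are equal, so
\begin{equation}\label{mass}
\mu(B_i')\leq1,\qquad \mu(B_i)\geq1-\mu(A).
\end{equation}
For small $\cO$, the mass outside the balls $B_{r_0/2}(x_i)$ is at most a prescribed $\epsilon_0<1$. In particular, no atom of $\mu$ exceeds $1$.

Consider a sequence with $u^p\in\cF$, $\Vert u\Vert_2\to0$ and $\limsup E(u)\leq k\Lambda$. By Theorem \ref{known}.i, every limit of $u^p$ consists of $k$ atoms of mass $1$. By \eqref{disj} it lies in $F$. This proves the second claim.

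If the first claim fails, there is a sequence with $\epsilon=\Vert u\Vert_2\to0$ and $E(u)\leq k\Lambda+o(\epsilon^2)$.

\emph{Step 1: $\Vert u\Vert_{L^p(A)}\leq C\epsilon$.} Choose smooth functions $\eta_i\geq0$ with $\sum_{i=0}^k\eta_i^2=1$. For $i\geq1$ we require that $\eta_i$ is supported in $B_i'$ and equals $1$ on $B_{r_0/2}(x_i)$. Then $E(u)\geq\sum E(\eta_iu)-C\epsilon^2$. H\"older's inequality and \eqref{mass} give
\[ \int\eta_i^2u^p\leq\Vert\eta_iu\Vert_p^2\quad(i\geq1),\qquad \int\eta_0^2u^p\leq\epsilon_0^{2/n}\Vert\eta_0u\Vert_p^2 .\]
Using \eqref{loc} for $i\geq1$ and coercivity for $i=0$, we find
\[ E(u)\geq k\Lambda+\big(c-\Lambda\epsilon_0^{2/n}\big)\Vert\eta_0u\Vert_p^2-C\epsilon^2 .\]
For small $\epsilon_0$ it follows that $\Vert\eta_0u\Vert_p\leq C\epsilon$.

\emph{Step 2: $\int u^{p-1}=o(\epsilon)$.} H\"older's inequality gives the bound $C\epsilon^{p-1}$ for $n\geq6$, and $C\epsilon^{3/2}$ for $n=5$.

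Let $n=4$ and $i\geq1$. We have $\Vert\eta_iu\Vert_4\to1$ and $E(\eta_iu)\to\Lambda$. So the symmetrizations $v$ of $\eta_iu$ form a minimizing sequence on $\R^4$. The ratio $\int v^3/\Vert v\Vert_2$ is invariant under dilations. We may therefore assume that $v$ converges in $L^4$ to an extremal. The extremals are not in $L^2(\R^4)$, so $\Vert v\Vert_2\to\infty$. For every $R$,
\[ \int v^3\leq C_R+\Vert v\Vert_2\,\Vert v\Vert^2_{L^4(|x|>R)} .\]
Hence the ratio tends to zero. The term with $\eta_0u$ is controlled by Step 1.

\emph{Step 3.} Write $u=w+\sum u_i$, where $u_i$ is the $E$-orthogonal projection of $u$ onto $H_0^1(B_i)$. Then $(\Delta+h)w=0$ in $B_i$, so $|w|\leq C\Vert w\Vert_{H^1}$ on $B_i'$. Convexity, \eqref{mass} and the first two steps give
\[ \Vert u_i\Vert_p^p\geq\int_{B_i}\big(u^p-p\,u^{p-1}|w|\big)\geq1-o(\epsilon^2)-o(\epsilon)\Vert w\Vert_{H^1}.\]
The same lower bound then holds for $\Vert u_i\Vert_p^2$. By \eqref{loc} and coercivity,
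\begin{align*}
E(u)&=E(w)+\sum_iE(u_i)\\
&\geq k\Lambda+c\Vert w\Vert_{H^1}^2+c\sum_i\Vert u_i\Vert_2^2-o(\epsilon^2)-o(\epsilon)\Vert w\Vert_{H^1}\ \geq\ k\Lambda+c'\epsilon^2 .
\end{align*}
This is a contradiction.
\end{proof}

Next we define the test functions. Let $\rho$ be a smooth function on $M\times M$ that equals $\dist^2$ near the diagonal and is positive off it. Let $u_{x,\epsilon}$ be the function $(\epsilon^2+\rho(x,\cdot))^{-(n-2)/2}$, normalized in $L^p$. For $n\geq4$, Aubin's computation \cite{Au} gives
\[ E(u_{x,\epsilon})=\Lambda+O(\epsilon^2|\log\epsilon|)\leq\Lambda+C\epsilon^{3/2}\]
for small $\epsilon$, uniformly in $x$.

Now let $Y$ be the compact set of all $y\in\cP_k$ that are supported in a fibre of $\pi$, and let $Y_0=Y\cap\cP_{k-1}$. Let $u_{y,\epsilon}\in\cS$ be the positive multiple of
\[ \Big(\int_Mu_{x,\epsilon}^2\,dy(x)\Big)^{1/2}.\]
It depends continuously on $y$ and $\epsilon$.

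\begin{lem}\label{tests}
If $y\in Y$ has $j$ atoms, then
\[ \cE(u_{y,\epsilon})\leq\min\big\{j(1+C\epsilon^{3/2}),\ C/\epsilon\big\}\]
for small $\epsilon$, with $C$ independent of $j$ and $k$.
\end{lem}

\begin{proof}
By homogeneity we may take $u^2=\sum a_iu_i^2$ with $\sum a_i=1$ and $u_i=u_{x_i,\epsilon}$. The Cauchy--Schwarz inequality gives $|du|^2\leq\sum a_i|du_i|^2$. Hence $E(u)\leq\Lambda+C\epsilon^{3/2}$. Moreover, $\int u^p\geq\sum a_i^{p/2}\geq j^{1-p/2}$. This proves the first bound.

By (F1), the fibre splits into $m\leq C/\epsilon$ sets of diameter at most $\epsilon$. Let $b_1,\dots,b_m$ be their total weights. The terms $a_iu_i^2$ belonging to the $\nu$-th set add up to at least $c\,b_\nu\epsilon^{2-n}$ on a ball of radius $\epsilon$. Thus $\int u^p\geq c\sum b_\nu^{p/2}\geq c\,m^{1-p/2}$, which is the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
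Let $k=2^l$ be large, and let $\epsilon_k=2C/k$ with $C$ from Lemma \ref{tests}. For $\epsilon\leq\epsilon_k$ we have
\[ \cE(u_{y,\epsilon})\leq k+\gamma_k,\qquad\gamma_k=C'k^{-1/2}.\]
Moreover, $\cE(u_{y,\epsilon})<k$ if $y\in Y_0$ or $\epsilon=\epsilon_k$.

We claim that $\cE|_\cS$ has a Palais--Smale sequence at some level $c_k\in(k,k+2\gamma_k]$. Suppose that it does not. Take $\delta$ from Lemma \ref{barrier}. Since $E(u_+)\leq E(u)$, that lemma gives a $\gamma\in(0,\gamma_k)$ with the following property. If $u\in\cS$, $u_+^p\in\cF$, $\Vert u_+\Vert_2\leq\delta$ and $\cE(u)\leq k+\gamma$, then
\begin{equation}\label{conseq}
\Vert u_+\Vert_2<\delta,\qquad u_+^p\notin\partial\cF,\qquad\cE(u)\geq k .
\end{equation}
The deformation lemma gives a continuous map $\Theta:\{\cE\leq k+\gamma_k\}\to\{\cE\leq k+\gamma\}$ that fixes $\{\cE\leq k+\gamma/4\}$.

Choose $\epsilon'$ so small that $\cE(u_{y,\epsilon'})\leq k+\gamma/4$ and $\Vert u_{y,\epsilon'}\Vert_2<\delta$ for all $y\in Y$. Let $\mu$ be the concatenation of the two homotopies
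\[ (1-t)y+t\,u_{y,\epsilon'}^p\quad(0\leq t\leq1),\qquad (\Theta u_{y,\epsilon})_+^p\quad(\epsilon'\leq\epsilon\leq\epsilon_k).\]
As $\epsilon'\to0$, the measures in the first part become uniformly close to measures supported in $\mathrm{supp}\,y$. By \eqref{disj}, for small $\epsilon'$ this part avoids $\partial\cF$, and it avoids $\cF$ if $y\in Y_0$.

Let $A_0\subset\mu^{-1}(\cF)$ consist of all points in the first part, together with those in the second part where $\Vert(\Theta u_{y,\epsilon})_+\Vert_2\leq\delta$. By \eqref{conseq}, $A_0$ is open and closed in $\mu^{-1}(\cF)$. Again by \eqref{conseq}, it misses $\mu^{-1}(\partial\cF)$, the points over $Y_0$, and the final time. This contradicts Lemma \ref{link} with $\cW'=\cB$, and the claim follows.

By Theorem \ref{known}.ii, for each large $k=2^l$ there is a solution $u_k$ of \eqref{ELs} such that the fractional part of $\cE(u_k)$ lies in $(0,2\gamma_k]$. Since $\gamma_k\to0$, infinitely many of the $u_k$ are distinct.
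\end{proof}

\begin{proof}[Proof of Corollary \ref{BBc}]
Testing \eqref{ELs} with the first eigenfunction of $\Delta+h$ shows that coercivity is necessary. Now assume coercivity. The case $n=3$ is contained in \cite{BB}, so let $n\geq4$. If $h<h_g$ somewhere, Aubin's theorem \cite{Au} gives a minimizer. If $h\equiv h_g$, then \eqref{ELs} is the Yamabe equation in a positive conformal class, which is solvable, see \cite{LP}. In the remaining case $h>h_g$ somewhere, and Theorem \ref{main2} applies.
\end{proof}

\begin{ex}
Let $n\geq4$, and let $W\geq0$ be a nonzero smooth function on $\R^n$ with compact support. By stereographic projection and Theorem \ref{main2}, the equation $\Delta u+Wu=u^{(n+2)/(n-2)}$ has infinitely many positive solutions of finite energy. Neither the smallness of $\Vert W\Vert_{n/2}$ assumed in \cite{BeC} nor the radial symmetry assumed in \cite{CWY} is needed.
\end{ex}

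\begin{appendix}
\section{Configurations in a fibre}\label{app}

We construct $F$ and prove Lemma \ref{link}. The cycle and its Euler number are known, cf.\ \cite{Gro,KHA,BZ}. We use Alexander--Spanier cohomology with coefficients in $\Z/2$.

For each of the $k-1$ words $w$ of length less than $l$ in the signs $\pm1$, take a vector $e_w\in S^{n-1}$. These vectors determine $k=2^l$ distinct points
\[ x_{\varepsilon_1\dots\varepsilon_l}=\sum_{j=1}^l4^{-j}\,\varepsilon_j\,e_{\varepsilon_1\dots\varepsilon_{j-1}}\in\R^n .\]
Reversing $e_w$ and exchanging the two subtrees below $w$ permutes the points. These operations generate a group of order $2^{k-1}$, which acts freely on $(S^{n-1})^{k-1}$. The quotient $\hat F$ is a closed manifold of dimension $(n-1)(k-1)$. We identify $\R^n$ with an open subset of $U$. Then $\sum\delta_{x_i}$ defines a map $\hat F\to\cB$, and $F$ is its image.

Let $\mathcal V\to\cB$ be the vector bundle whose fibre at $y$ consists of the maps $\mathrm{supp}\,y\to\R^{n-1}$ with sum zero. Its rank is $(n-1)(k-1)$. Let $e$ be its top Stiefel--Whitney class.

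\begin{lem}\label{euler}
We have $\langle e,[\hat F]\rangle=1$, and $e$ vanishes on $\cB\setminus Z$.
\end{lem}

\begin{proof}
Restricting $\pi$ to $\mathrm{supp}\,y$ and subtracting the mean defines a section of $\mathcal V$ with zero set $Z$. This proves the second claim.

Over $\hat F$ we use the linear projection $\R^n\to\R^{n-1}$ in place of $\pi$. The formula above defines a linear isomorphism from $(\R^n)^{k-1}$ onto the $k$-tuples with sum zero, and it acts on each coordinate separately. So the section vanishes exactly when all $e_w$ are vertical, and it does so transversally. There are $2^{k-1}$ such points, and they give a single zero on $\hat F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{link}]
Suppose that $A_0$ meets none of the three sets. Choose a compact neighbourhood $\mathcal N$ of $A_0$ in $Y\times[0,1]$ with $\mu(\mathcal N)\subset\cO$. We may assume that it is disjoint from $Y_0\times[0,1]$, from $Y\times\{1\}$ and from $\mu^{-1}(\cF)\setminus A_0$. Then the compact sets
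\[ \Xi\mu(\partial\mathcal N)\qquad\text{and}\qquad\{y\in Y\ |\ (y,0)\notin\mathrm{int}\,\mathcal N\}\]
miss $F$. Let $\cW\subset\cW'$ be an open neighbourhood of $F$ that misses both.

Define a map from $Y\times[0,1]$ to the one-point compactification $\cW^+$ as follows. It equals $\Xi\mu$ on $\mathcal N\cap(\Xi\mu)^{-1}(\cW)$, and it sends all other points to $\infty$. This map is continuous. It is a based null-homotopy of the collapse map
\[ Y/Y_0=(Z\cap\cW')^+\longrightarrow\cW^+ .\]

Let $\alpha\in H_c^*(\cW)$ be Poincar\'e dual to the image of $[\hat F]$, and extend it by zero to $\cW'$. By the null-homotopy, $\alpha$ restricts to zero in $H_c^*(Z\cap\cW')$. It therefore comes from $H_c^*(\cW'\setminus Z)$. Since $e$ vanishes off $Z$, we get $\alpha\cup e=0$. But $\langle\alpha\cup e,[\cW']\rangle=\langle e,[\hat F]\rangle=1$ by Lemma \ref{euler}, a contradiction.
\end{proof}
\end{appendix}

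\end{document}
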